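\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\def\qp{{\mathbf Q_p}}
\def\qbar{{\overline{\mathbf Q}_p}}
\def\P{{\mathbf P}}
\def\O{{\mathcal O}}
\def\T{{\mathbf T}}
\def\R{{\mathscr R}}
\def\E{{\mathscr E}}
\def\D{{\mathscr D}}
\def\M{{\mathscr M}}
\def\HH{{\mathscr H}}
\def\FF{{\mathscr F}}
\def\m{{\mathfrak m}}
\def\slt{{\mathfrak{sl}_2}}
\def\pr{{\mathrm{pr}}}
\def\hot{\mathbin{\widehat\otimes}}
\def\mat#1#2#3#4{{\big(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\big)}}

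\begin{document}
\title[Lubin--Tate $(\varphi,\Gamma)$-modules and local-global compatibility]{Lubin--Tate $(\varphi,\Gamma)$-modules and local-global compatibility for $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\qp$ and $\sigma$ an embedding of $F$. We determine the locally $\sigma$-analytic vectors in the Hecke eigenspaces of the completed cohomology of a definite quaternion algebra, at every non-Eisenstein point whose local Galois representation is not trianguline. They form a finite direct sum of copies of one representation $\Pi(\Delta)$ of $\GL_2(F)$. This representation is cut out of a sheaf $\Delta\boxtimes\P^1$, as proposed by Colmez, where $\Delta$ is a Lubin--Tate $(\varphi,\Gamma)$-module attached to the local Galois representation. In particular these vectors are local up to multiplicity, and they determine $\Delta$. The point need not be classical, and $p$ and $F$ are arbitrary.
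\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local-global compatibility beyond $\GL_2(\qp)$}

The $p$-adic Langlands correspondence for $\GL_2(\qp)$ rests on two theorems. Colmez \cite{Col10} turns a $(\varphi,\Gamma)$-module of rank $2$ into an equivariant sheaf on $\P^1$, and extracts a representation from its global sections. Emerton \cite{Em} shows that this representation describes the Hecke eigenspaces of completed cohomology.

Let now $F/\qp$ be finite, $G=\GL_2(F)$ and $C=\mathbf C_p$. Fix an embedding $\sigma\colon F\to C$; \emph{analytic} will mean locally $\sigma$-analytic. In \cite{Col16}, Colmez proposed that an analytic Lubin--Tate $(\varphi,\Gamma)$-module $\Delta$ of rank $2$ over the Robba ring should give an exact sequence
\begin{equation}\label{eq:ses}
0\to\Pi(\Delta)^*\otimes\omega\to\Delta\boxtimes_\omega\P^1\to\Pi(\Delta)\to0
\end{equation}
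with $\Pi(\Delta)$ an analytic representation of $G$. He built such sequences out of principal series in the trianguline case. For $F=\qp$, Gaisin and Rodrigues Jacinto \cite{GRJ} extended this construction to regular trianguline families, with eigenvarieties in view. Our purpose is to show that, for non-trianguline $\Delta$ and any $F$, Colmez's recipe gives the representations found in completed cohomology.

We first describe the local objects. Let $V$ be a two-dimensional $\qbar$-representation of $\mathcal G_F$ which is de Rham at each embedding $\tau\ne\sigma$. In the $B$-pair of $V$, replace the lattice at each such $\tau$ by $\mathbf B_{\rm dR}^+\otimes D_{{\rm dR},\tau}(V)$. By work of Berger and Poyeton (\cite{Ber}, \cite[Theorem A]{Poy}), the result corresponds to an analytic Lubin--Tate $(\varphi,\Gamma)$-module. We write $\Delta(V)$ for its base change to $C$. It is in general not \'etale, and it forgets only the Hodge filtrations away from $\sigma$.

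If $\Delta$ has rank $2$ and determinant $\omega\chi$, the $G$-module $\Delta\boxtimes_\omega\P^1$ is defined in \S\ref{ss:sheaf}. Let $M(\Delta)$ be its smallest closed $G$-stable subspace containing the eigenvectors of $\mat\pi001$, where $\pi$ is a uniformizer, and put
\[
\Pi(\Delta)=(\Delta\boxtimes_\omega\P^1)/M(\Delta).
\]

On the global side, let $K$ be a totally real field with a place $\mathfrak p\mid p$ such that $K_{\mathfrak p}=F$. Take a totally definite quaternion algebra over $K$, split above $p$, and a large finite extension $L/\qp$. Fix a level away from $\mathfrak p$, algebraic weights at the other $p$-adic places, and a locally algebraic central character $\zeta$ of parallel weight $\kappa$. Let $\widehat S$ be the Banach space of continuous $L$-valued automorphic forms with these data, localized at a maximal ideal of the Hecke algebra whose residual Galois representation is absolutely irreducible. Let $\T$ be the localized Hecke algebra. Finally choose integers $k_\tau\ge1$ and $j_\tau$ with $2j_\tau+k_\tau-1=\kappa$, and set
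\[
W=\bigotimes_{\tau\ne\sigma}(\Sym^{k_\tau-1}\otimes{\det}^{j_\tau})^\tau,\qquad S=(\widehat S\otimes W^\vee)^{\sigma\text{-an}}\hot_LC.
\]
Let $\omega$ be the central character of $S$. For a point $x\colon\T\to\qbar$, let $S[x]$ be the eigenspace and $V_x$ the restriction to $\mathcal G_F$ of the associated Galois representation, normalized as in \S\ref{ss:classical}.

\begin{theo}\label{main}
Suppose that $S[x]\ne0$ and that $V_x$ is not trianguline. Then $V_x$ is de Rham at every $\tau\neq\sigma$. For $\Delta=\Delta(V_x)$, the representation $\Pi(\Delta)$ is analytic and admissible, the sequence \eqref{eq:ses} holds, and
\[
S[x]\cong\Pi(\Delta)^{\oplus m}\qquad\text{for some integer }m\ge1.
\]
\end{theo}

\begin{coro}\label{cor}
Keep the assumptions of Theorem \ref{main}.
\begin{enumerate}
\item The representation $S[x]$ determines $\Delta(V_x)$.
\item Every proper closed subrepresentation of $\Pi(\Delta)$ consists of $\slt$-finite vectors. If the difference of the $\sigma$-Sen weights of $V_x$ is not a non-zero integer, then $\Pi(\Delta)$ is topologically irreducible.
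\item If $V_x$ is de Rham at $\sigma$ with distinct weights, then $x$ is classical.
\end{enumerate}
\end{coro}

For $F\ne\qp$, principal series were found in such eigenspaces at crystalline points by Ding \cite{Din}, following a conjecture of Breuil \cite{Bre}. The closest result to ours is due to Qiu and Su \cite{QS}, who work with unitary Shimura curves. They prove the analogue of Corollary \ref{cor}(3). At \emph{classical} points they also describe the $\sigma$-analytic vectors, through the Drinfeld tower and Igusa curves, and deduce locality. Theorem \ref{main} allows arbitrary Sen weights at $\sigma$, and its description by $(\varphi,\Gamma)$-modules appears to be new at classical points as well. We do not treat trianguline points, we do not compute $m$, and we say nothing about vectors which are non-algebraic at several embeddings.

\subsection{The proof of the compatibility}

We follow the plan of \cite{Em}: put the local correspondence in a family over the Hecke algebra, form a multiplicity module, and use the density of classical points. For $F=\qp$ this relies on integral structures and on the correspondence modulo $p$. Neither is available for $\Delta\boxtimes_\omega\P^1$ in general, so each step needs another argument.

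The sheaf is obtained by integrating the infinitesimal action which Dospinescu \cite{Dos} computed for $F=\qp$. The subspace $M(\Delta)$ is explicit at crystabelline points. We propagate it to the whole family through the spaces $\Delta^{\psi=\alpha}$, whose relevance goes back to \cite{Col10} and \cite{CD}. The key estimate, Lemma \ref{gap}, says that $\mat1\O01$ acts with a better radius of convergence outside $\O$ than on $\O$. It implies that the family so obtained is finitely generated over a distribution algebra. A compactness argument then gives a finite multiplicity module. At de Rham points the evaluation map could still have a locally algebraic cokernel, and we exclude this by Lie algebra cohomology.

\medskip
\textbf{Structure of the paper.} In \S\ref{s:prel} we construct the sheaf. In \S\ref{s:est} we study $\psi-\alpha$ and prove a finiteness criterion. The local correspondence in families occupies \S\ref{s:corr}, and the main results are proved in \S\ref{s:glob}. The appendix interpolates $\Delta(V)$ in families.

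\subsection{Notations}

Let $\O$ be the ring of integers of $F$, $q$ the size of its residue field, $v$ the valuation with $v(\pi)=1$, and $\chi=\sigma\cdot q^{-v}$. We view $F$ inside $C$ by $\sigma$, and write $\gamma_u$ for the elements of $\Gamma=\O^\times$. The group $G$ acts on $\P^1=\P^1(F)$ by homographies. We put
\[
a=\mat\pi001,\quad w=\mat0110,\quad s=wa,\quad g_{b,n}=\mat{\pi^n}b01,\quad I_n=\mat{\O^\times}\O{\pi^n\O}{\O^\times},\quad I=I_1.
\]
We fix an analytic character $\omega\colon F^\times\to C^\times$, of weight $\kappa$; twisting by $\omega$ means twisting by $\omega\circ\det$. The letter $A$ denotes a $C$-affinoid algebra. Radii lie in $p^{\mathbf Q}$. The spaces we dualize are of countable type, so the Hahn--Banach theorem holds for them over $C$.

\section{Preliminaries}\label{s:prel}

\subsection{Relative Robba rings}

Let $T$ be the coordinate on the Lubin--Tate group with $[\pi](T)=\pi T+T^q$. By \cite{ST01}, the ring $\R^+$ of functions on the open unit disc is the algebra of analytic distributions on $\O$. The Dirac mass at $b$ is $\eta(b)=\exp(bt)$, where $t$ is a multiple of the Lubin--Tate logarithm. For an interval $J$, let $\R_A^J$ be the ring of functions on $\Sp A\times\{|T|\in J\}$, and let $\R_A=\bigcup_\rho\R_A^{[\rho,1[}$. The operators $\varphi$ and $\gamma_u$ send $T$ to $[\pi](T)$ and $[u](T)$.

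A $(\varphi,\Gamma)$-module $\Delta$ over $\R_A$ comes from a finite projective module $\Delta^{[\rho_0,1[}$; we increase $\rho_0<1$ when convenient. We always require $\Gamma$ to act analytically on $\Delta^J$, for the operator norm, when $J$ is compact. Let $\nabla$ be the derivative of this action. With $J_n=J^{1/q^n}$ we have
\begin{equation}\label{eq:dec}
\Delta^{J_n}=\bigoplus_{b\in\O/\pi^n}\eta(b)\varphi^n(\Delta^J).
\end{equation}
As usual $\psi$ is the left inverse of $\varphi$ which kills $\eta(b)\varphi(\Delta)$ for $b\in\O^\times$, and $\Res_{\O^\times}=1-\varphi\psi$. The matrix $\mat{\pi^nu}b01$, for $n\geq0$ and $b\in\O$, acts by $\eta(b)\varphi^n\gamma_u$, and scalars act by $\omega$.

Choose $e_i\in\Delta^{[\rho_0,1[}$ and linear forms $\ell_i$ with $z=\sum\ell_i(z)e_i$. The \emph{coefficients} of $z$ are the Laurent coefficients of the $\ell_i(z)$. The Gauss norms of the $\ell_i(z)$ give norms $|z|_J$ and $|z|_\rho$. Let $\pr_k^+z$ be obtained by keeping the terms of degree $\ge k$ in each $\ell_i(z)$, and let $\pr_k^-=1-\pr_k^+$. Put $\rho_n=\rho_0^{1/q^n}$ and $\Delta[m,n]=\Delta^{[\rho_m,\rho_n]}$.

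\begin{defi}
A continuous $A$-linear operator on $\Delta$ is \emph{smoothing} if it extends continuously to maps $\Delta[m,n]\to\Delta[\max(m-1,1),n+1]$ for all $1\le m\le n$. It is \emph{small} if moreover its norm on $\Delta[2,2]$ is less than $1$.
\end{defi}

\begin{lemm}\label{smooth}
If $\theta$ is small, then $1-\theta$ is invertible on $\Delta$ and on each $\Delta[m,n]$, $m\geq1$. Every smoothing operator is the sum of a small one and of an operator $z\mapsto\sum\lambda_l(z)y_l$, with finitely many $y_l\in\Delta$ and continuous forms $\lambda_l\colon\Delta\to A$.
\end{lemm}

\begin{proof}
A power of $\theta$ maps $\Delta[m,n]$ to $\Delta[2,2]$, and another maps $\Delta[2,2]$ to $\Delta[m,n]$. Hence $\sum\theta^i$ converges on $\Delta[m,n]$. For any smoothing $\theta$, the operator $\theta\circ(\pr_N^++\pr_{-N}^-)$ is small for large $N$: estimate its two terms through the circles of radii $\rho_1$ and $\rho_3$.
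\end{proof}

\subsection{The $G$-module $\Delta\boxtimes_\omega\P^1$}\label{ss:sheaf}

Let $P=X^2-(\kappa+1)X+\nu$ with $\nu\in A$. Call $\Delta$ a \emph{$P$-module} if $P(\nabla)\Delta\subset t\Delta$. Following \cite{Dos}, we let $\mathfrak{gl}_2$ act on such a module by
\begin{equation}\label{eq:lie}
\mat1000=\nabla,\quad\mat0001=\kappa-\nabla,\quad u^+=\mat0100=t,\quad u^-=\mat0010=-t^{-1}P(\nabla).
\end{equation}
Indeed $\nabla t=t(\nabla+1)$, so $[u^+,u^-]=P(\nabla+1)-P(\nabla)=2\nabla-\kappa$. From $\eta(b)\nabla\eta(-b)=\nabla-bt$ we get $\eta(b)u^-\eta(-b)=u^-+b(2\nabla-\kappa)-b^2t$. Hence $gX=\mathrm{Ad}(g)(X)g$ for $X\in\mathfrak{gl}_2$ and for all the upper triangular matrices $g$ acting so far.

\begin{prop}\label{action}
For $\rho_0$ close to $1$, the group $I$ acts compatibly on the $\Delta^J$, for $J\subset[\rho_0,1[$ compact, and analytically for the operator norm. This action extends that of the upper triangular subgroup $B_0\subset I$, has derivative \eqref{eq:lie}, and satisfies
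\begin{equation}\label{eq:ind}
g\cdot(g_{b,n}z)=g_{g(b),n}\big((g_{g(b),n}^{-1}\,g\,g_{b,n})\cdot z\big)\qquad(g\in I,\ b\in\O,\ n\ge0).
\end{equation}
It is functorial in the $P$-module $\Delta$ and commutes with base change.
\end{prop}

\begin{proof}
Fix a compact $J$. The operators \eqref{eq:lie} are bounded on $\Delta^J$, and uniformly so on subintervals. A small principal congruence subgroup therefore acts by the exponential series. This action is normalized by $B_0$ and agrees with that of $B_0$ on the intersection. So $I_N$ acts on $\Delta^J$ for $N$ large.

The matrix $g_{g(b),n}^{-1}gg_{b,n}$ lies in $I$, and its lower left entry is $\pi^n$ times that of $g$. By \eqref{eq:dec}, formula \eqref{eq:ind} thus turns the action of $I_N$ on $\Delta^J$ into an action of $I_{\max(N-n,1)}$ on $\Delta^{J_n}$. It is the representation induced from the stabilizer of $\pi^n\O$. It extends the action of $B_0$ and has derivative \eqref{eq:lie}, so on $I_{N'}$, for $N'$ large, it equals the action constructed directly on $\Delta^{J_n}$. The case $n=1$ of this remark shows that the actions of $I$ on $\Delta^{J_n}$ induced from $J$ and from $J_1$ agree for large $n$. Now take $J=[\rho,\rho^{1/q^2}]$. For large $n$ the actions on the $\Delta^{J_n}$ agree on overlaps, and we glue them.
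\end{proof}

The element $s$ normalizes $I$ and exchanges $\O$ and $\P^1-\O$. Define
\[
\E=\Delta\boxtimes_\omega\P^1=\Delta\oplus s\Delta,
\]
the induction of $\Delta$ from $F^\times I$ to the normalizer of $I$. By \eqref{eq:dec} and \eqref{eq:ind} for $n=1$, we also have $\E=s\Delta\oplus\bigoplus_bg_{b,1}\Delta=\mathrm{Ind}_I^{\GL_2(\O)}(s\Delta)$ as $I$-modules. Since $G$ is the amalgam of $F^\times\GL_2(\O)$ and of the normalizer of $I$ along $F^\times I$, it acts on $\E$. We write $z=z_0+sz_\infty$ and $\E^J=\Delta^J\oplus s\Delta^J$. By construction
\begin{equation}\label{eq:sheaf}
(a^{-1}z)_0=\psi(z_0),\qquad z_0=\sum_{b\in\O/\pi}\eta(b)\varphi\big((g_{b,1}^{-1}z)_0\big).
\end{equation}

The ring $\R_A^+$ acts on $\E$ through $\mat1\O01$. We have $f\cdot z=fz_0+s(f*z_\infty)$, where $*$ denotes the action on $\Delta$ through $b\mapsto\mat10{\pi b}1$.

\begin{lemm}\label{gap}
For $\rho_0$ close to $1$ and every $\rho\ge\rho_0$, there is a constant $c$ such that $|f*z|_\rho\le c\,|f|_{\rho^q}|z|_\rho$.
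\end{lemm}

\begin{proof}
Write $\rho=r^{1/q^n}$, with $r$ in a fixed compact interval. On the summand $g_{b,n}\Delta^{[r,r]}$, the matrix $\mat10{\pi^n\beta}1$ acts through
\[
j_{b,\epsilon}(\beta)=1+\beta\mat{-\epsilon b}{-b^2}{\epsilon^2}{\epsilon b},\qquad\epsilon=\pi^n.
\]
So $\varphi^{n-1}(T)*$ acts on this summand as the integral of $j_{b,\epsilon}$ against the distribution $T$. Since $I_N$ acts analytically, this integral is continuous in $(b,\epsilon)\in\O\times\pi^N\O$ for the operator norm, uniformly in $r$. For $\epsilon=0$ it is multiplication by $[-b^2](T)$, of norm at most $r$. Hence it has norm at most $r$ for all large $n$. To conclude, write $f=\sum_{b\in\O/\pi^{n-1}}\eta(b)\varphi^{n-1}(f_b)$ with $|f_b|_r\le c\,|f|_{\rho^q}$.
\end{proof}

\subsection{Duality}\label{ss:dual}

Suppose that $\Delta$ has rank $2$ and that $\det\Delta\cong\R_A(\omega\chi)$. It is a $P$-module for its Sen polynomial $P$. The formula
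\[
\{z,z'\}=\mathrm{res}\big(\gamma_{-1}(z)\wedge z'\,dt\big)
\]
identifies $\Delta$ with its continuous $A$-linear dual. The decomposition \eqref{eq:dec} is orthogonal, and $\mathrm{res}(\varphi(f)dt)=\chi(\pi)^{-1}\mathrm{res}(fdt)$. It follows that upper triangular matrices $g$ multiply the pairing by $\omega(\det g)$, and that $\psi^*=\omega(\pi)^{-1}\varphi$. As $t^*=-t$, $\nabla^*=\kappa-\nabla$ and $P(\kappa+1-X)=P(X)$, we get $(u^-)^*=-u^-$. By the construction of the action, the perfect pairing
\[
[z,z']=\{z_0,z_0'\}+\omega(\det s)\{z_\infty,z'_\infty\}
\]
on $\E$ satisfies $[gz,gz']=\omega(\det g)[z,z']$ for all $g\in G$. It is symmetric up to sign.

For $\alpha\in A^\times$, put $\Theta_\alpha=a^{-1}-\alpha$. Since $s^{-1}a^{-1}=\pi^{-1}w$ and $ws=a$,
\begin{equation}\label{eq:theta}
(\Theta_\alpha z)_0=(\psi-\alpha)z_0,\qquad(\Theta_\alpha z)_\infty=\omega(\pi)^{-1}w\Res_{\O^\times}z_0+(\psi-\alpha)^*z_\infty.
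\end{equation}
For $A=C$, we call $\Delta$ \emph{irreducible} if it has no sub-$(\varphi,\Gamma)$-module of rank $1$.

\subsection{Principal series}

Let $\delta_1,\delta_2\colon F^\times\to C^\times$ be analytic characters with $\delta_1\delta_2=\omega\chi$, and let $\delta=\delta_1\delta_2^{-1}\chi^{-1}$. As in \cite{Col16} and \cite{GRJ}, $B(\delta_1,\delta_2)$ is the space of analytic functions $\phi$ on $F$ such that $\delta(y)\phi(1/y)$ extends analytically to $0$, with
\[
\big(\mat{a'}{b'}{c'}{d'}\phi\big)(y)=\delta_2(a'd'-b'c')\,\delta(a'-c'y)\,\phi\Big(\frac{d'y-b'}{a'-c'y}\Big).
\]
Let $P$ have the weights of $\delta_1,\delta_2$ as roots. Restriction of distributions to $\O$ gives
\begin{equation}\label{eq:ps}
B(\delta_1,\delta_2)^*\otimes\omega\cong\R^+(\delta_2)\boxtimes_\omega\P^1:=\R^+(\delta_2)\oplus s\R^+(\delta_2)\subset\R(\delta_2)\boxtimes_\omega\P^1.
\end{equation}
Indeed, on distributions supported in $\O$ the upper triangular matrices act as on $\R^+(\delta_2)$. The relation $u^+u^-=-P(\nabla)$ holds on both sides and $t$ is injective, so $u^-$ acts in the same way too. Small subgroups act by exponentials for each norm, and \eqref{eq:ind} holds on both sides. Hence the actions of $I$, and then of $G$, agree.

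\subsection{Coadmissible modules}\label{ss:coad}

Let $\D$ be the quotient of the algebra of analytic $C$-valued distributions on $I$ on which $\O^\times$ acts by $\omega$. We have $\D=\varprojlim\D_n$, where $\D_n$ is a crossed product of the completed enveloping algebra of $p^n\slt(\O)$ with a finite group. The algebras $A\hot\D_n$ are noetherian, with flat transition maps. Over a discretely valued field this is the theory of \cite{ST03}; over $C$ see \cite[\S\S4.1, 6.5]{Ard}. So $\D_A=A\hot\D$ is a Fr\'echet--Stein algebra. By \cite[\S3]{ST03}, finitely generated Fr\'echet $\D_A$-modules are coadmissible, maps between coadmissible modules have closed image, and the functor $Y\mapsto Y_n=(A\hot\D_n)\otimes_{\D_A}Y$ is exact on them, with $Y=\varprojlim Y_n$.

\section{Finiteness results}\label{s:est}

In this section and the next, $\Delta$ is as in \S\ref{ss:dual}.

\subsection{The operator $\psi-\alpha$}

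Splitting Laurent series as below is the usual way to study $\psi$ in families, cf.\ \cite[\S3.3]{KPX}.

\begin{prop}\label{psi}\leavevmode
\begin{enumerate}
\item Let $\alpha\in A^\times$ and let $x\in\Sp A$ be such that $\Delta_x$ is irreducible. There are $d\in A$ with $d(x)\ne0$, and a continuous $A$-linear operator $\Lambda$ on $\Delta$, such that $(\psi-\alpha)\Lambda=d$.
\item For all $\alpha$ in a non-empty open subset of $C^\times$, such a $\Lambda$ exists with $d=1$, and there are finitely many $y_i\in\Delta^{\psi=\alpha}$ such that the $\psi(\eta(-1)y_i)$ generate $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda_0=\varphi\,\pr_k^+-\alpha^{-1}\pr_k^-$. Then $(\psi-\alpha)\Lambda_0=1-\theta$, where $\theta=\alpha\varphi\,\pr_k^++\alpha^{-1}\psi\,\pr_k^-$ is smoothing.

(1) By Lemma \ref{smooth} there is $\Lambda_1$ with $(\psi-\alpha)\Lambda_1z=z-\sum\lambda_l(z)y_l$. So the cokernel of $\psi-\alpha$ is a finite $A$-module, and its fibre at $x$ is Hausdorff and dual to $\Delta_x^{\varphi=\alpha(x)\omega(\pi)}$. If this finite-dimensional space were non-zero, it would contain an eigenvector of $\Gamma$, contrary to irreducibility. Hence some $d$ with $d(x)\ne0$ kills the cokernel. Write $dy_l=(\psi-\alpha)y_l'$ and take $\Lambda z=d\Lambda_1z+\sum\lambda_l(z)y'_l$.

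(2) On $\Delta[2,2]$ the two terms of $\theta$ have norms at most $c|\alpha|(\rho_1/\rho_2)^k$ and $c|\alpha|^{-1}(\rho_3/\rho_2)^k$. Since $\rho_1\rho_3<\rho_2^2$, the operator $\theta$ is small for $k$ large and $|\alpha|$ in an open interval. Then $\Lambda=\Lambda_0(1-\theta)^{-1}$ is a right inverse of $\psi-\alpha$, and it maps $\Delta[1,n]$ to $\Delta[1,n+1]$.

For $y\in\Delta$, the element $e(y)=(1+\alpha\Lambda)(\eta(1)\varphi(y))$ lies in $\Delta^{\psi=\alpha}$. We have $\psi(\eta(-1)e(y))=y+ry$, where $r$ maps $\Delta[0,n]$ continuously to $\Delta[0,n+1]$ for $n\ge1$. Fix $k'$ so large that $r\,\pr_{k'}^+$ is small. Put $y_i'=(1+r\,\pr_{k'}^+)^{-1}(T^Ne_i)$ and $y_i=e(\pr_{k'}^+y_i')$. Then
\[
\psi(\eta(-1)y_i)=T^Ne_i-\pr_{k'}^-y_i'=T^Ne_i-\sum\nolimits_lf_{il}e_l.
\]
The $f_{il}$ have only terms of degree less than $k'$, so $|f_{il}|_\rho\le c\rho_2^N$ for all $\rho\ge\rho_2$, with $c$ independent of $N$ and $\rho$. For large $N$, the matrix $T^N-(f_{il})$ is invertible on $[\rho_3,1[$.
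\end{proof}

\subsection{Orthogonality and finite generation}\label{ss:fin}

Let $N$ be a finite $A$-module. We extend the pairing to $(\E\otimes_AN)\times\E\to N$.

\begin{lemm}\label{reg}
Let $\mu\in\E^{[\rho,1[}$ and $z\in\E^{[\rho,1[}\otimes N$ satisfy $[z,\R^+\mu]=0$. Then $\gamma_{-1}(z_0)\wedge\mu_0$ converges for $\rho^q<|T|<1$. For $\rho^q<\rho'\le\rho$, its norm at $\rho'$ is at most $c|z|_\rho$, with $c$ independent of $z$.
\end{lemm}

\begin{proof}
For $n\ge0$ we have $\{z_0,T^n\mu_0\}=-\omega(\det s)\{z_\infty,T^n*\mu_\infty\}$. The left side is the coefficient of $T^{-n-1}$ in $(\gamma_{-1}(z_0)\wedge\mu_0)\,dt/dT$, and $dt/dT$ is a unit of $\R^+$. The right side has norm at most $c\rho^{qn}|z|_\rho$, by Lemma \ref{gap}.
\end{proof}

Suppose now that we are given finitely many $\mu_i\in\E^{[\rho_0,1[}$ such that the $(\mu_i)_0$ generate $\Delta^{[\rho_0,1[}$. Take $e_i=(\mu_i)_0$, write $f^+$ for the part of degree $\ge0$ of a Laurent series, and define
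\[
\Xi(z)=\sum\nolimits_i\ell_i(z_0)^+\cdot\mu_i+s\sum\nolimits_i\ell_i(z_\infty)^+\cdot\mu_i.
\]
The components of $(1-\Xi)z$ are sums of terms $fe_i$, with $f$ of negative degree, and of terms $f^+*(\mu_i)_\infty$. By Lemma \ref{gap},
\begin{equation}\label{eq:gain}
1-\Xi\ \text{ maps }\ \E^{[\rho',\rho]}\ \text{ continuously to }\ \E^{[\rho',\rho^{1/q}]}\qquad(\rho_0\le\rho'\le\rho).
\end{equation}

\begin{lemm}\label{fin}
Let $\rho_0\le\rho'<\rho$. Let $Y\subset\E^{[\rho',1[}\otimes N$ be a $\Xi$-stable $A$-submodule on which $|z|_{\rho'}\le c|z|_\rho$. Then $Y\subset\Xi(\E\otimes N)+Y'$ for some finite $A$-submodule $Y'\subset Y$.
\end{lemm}

\begin{proof}
On $Y$, the norm $\|\cdot\|$ of $[\rho,\rho^{1/q}]$ is equivalent to that of $[\rho',\rho^{1/q}]$. Let $Y^\circ$ be its unit ball. Let $\lambda\colon Y\to N^h$ record the coefficients of degree between $-n$ and $n$. We have $\|(1-\Xi)z\|\le c'|z|_\rho$ by \eqref{eq:gain}, and $\rho$ is interior to $[\rho',\rho^{1/q}]$. So for large $n$ we get $\|(1-\Xi)z\|\le|p|^2\|z\|$ on $\ker\lambda$.

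Let $A^+\subset A$ be the image of $\O_C\langle X_1,\dots,X_r\rangle$ in a presentation defining the norm. By a theorem of Kiehl (\cite[Satz 5.1]{Kie}, \cite[\S2.11]{Zav}), submodules of finite $A^+$-modules are almost finitely generated. Hence $p\lambda(Y^\circ)\subset\sum A^+\lambda(y_l)$ for finitely many $y_l\in Y^\circ$. Each $z\in Y^\circ$ is therefore $z^\sharp+z^\flat$, with $z^\flat\in p^{-1}\sum A^+y_l$ and $z^\sharp\in p^{-1}Y^\circ\cap\ker\lambda$. Thus $z\equiv\Xi z^\sharp+z^\flat$ modulo $pY^\circ$.

Iterating gives $z=\Xi y+z'$, with $z'\in Y'=\sum Ay_l$ and $y$ in the closure of $Y$ in $\E^{[\rho',\rho^{1/q}]}\otimes N$. Finally $y=z-z'+(1-\Xi)y$, so $y\in\E^{[\rho',1[}\otimes N$ by repeated use of \eqref{eq:gain}.
\end{proof}

\section{Construction of the correspondence}\label{s:corr}

\subsection{Principal points}

\begin{defi}
Let $A=C$. A \emph{principal structure} on $\Delta$ is a $G$-stable subspace $M$ of $\E$, closed in some $\E^{[\rho,1[}$, with the following property. There is an exact sequence $0\to\R(\delta_1)\to\Delta\to\R(\delta_2)\to0$, with $\delta_1\delta_2^{-1}\notin\chi\sigma^{\mathbf N}$, which induces an exact sequence
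\[
0\to\R^+(\delta_1)\boxtimes_\omega\P^1\to M\to\R^+(\delta_2)\boxtimes_\omega\P^1\to0.
\]
\end{defi}

\begin{lemm}\label{princ}
A principal structure satisfies $M=M^\perp$. For all but countably many $\alpha\in C^\times$, the following holds.
\begin{itemize}
\item[$(*_\alpha)$] If $y\in\Delta$ and $\mu\in M$ satisfy $(\psi-\alpha)y=\mu_0$, then there is $z\in M$ with $z_0=y$ and $\Theta_\alpha z=\mu$.
\end{itemize}
\end{lemm}

\begin{proof}
The residue pairing makes $\R^+$ its own orthogonal. So the pairing on $M$ descends to $\R^+(\delta_2)\boxtimes_\omega\P^1$, and it suffices to see that it vanishes there. By \eqref{eq:ps} it defines a $G$-map $B(\delta_1,\delta_2)^*\otimes\omega\to B(\delta_1,\delta_2)$. The Dirac mass at $\infty$ goes to a translation invariant function, which is zero because $\delta\notin\sigma^{\mathbf N}$. Dirac masses span a dense subspace, so the map is zero.

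The operator $\varphi-c$ is bijective on $\R^+$ for $c\in C^\times-\pi^{\mathbf N}$. Hence, for $\alpha$ outside a countable set, $\omega(\pi)^{-1}\varphi-\alpha$ is bijective on both $\R^+(\delta_i)$, and dually $\psi-\alpha$ is bijective on both $\R(\delta_i)/\R^+(\delta_i)$. By \eqref{eq:theta} and d\'evissage, $z\mapsto z_0$ is a quasi-isomorphism from $[\Theta_\alpha\colon M\to M]$ to $[\psi-\alpha\colon\Delta\to\Delta]$. This implies $(*_\alpha)$.
\end{proof}

\subsection{The correspondence in families}\label{ss:fam}

Suppose given a countable set $\Sigma\subset\Sp A$ such that $A\to\prod_{x\in\Sigma}C$ is injective, and a principal structure $M_x$ on $\Delta_x$ for each $x\in\Sigma$. For a finite $A$-module $N$, define the $G$-modules
\[
M=\{z\in\E:z(x)\in M_x\text{ for all }x\in\Sigma\},\qquad Z(N)=\{z\in\E\otimes_AN:[z,M]=0\}.
\]
By Lemma \ref{princ}, $[M,M]=0$. So $M\otimes N$ maps to $Z(N)$. As $\E$ is flat over $A$, the functor $Z$ is left exact.

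\begin{theo}\label{family}
The module $Z(N)$ is a finitely generated coadmissible $\D_A$-module. Let $x\in\Sp A$, with maximal ideal $\m$, be such that $\Delta_x$ is irreducible. Then:
\begin{enumerate}
\item $M(\Delta_x)$ is the image of $M$ in $\E_x$, and it is its own orthogonal.
\item $\Pi(\Delta_x)$ is admissible and \eqref{eq:ses} holds for $\Delta_x$.
\item $Z(N)/\m Z(N)\cong M(\Delta_x)\otimes_CN/\m N$.
\end{enumerate}
\end{theo}

\begin{proof}
\emph{Step 1: interpolation of $(*_\alpha)$.} We consider two situations. In the first, $A'=A$ and $\alpha\in C^\times$ satisfies $(*_\alpha)$ at every point of $\Sigma$. In the second, $A'=A\langle X\rangle$ and $\alpha=\alpha_0(1+pX)$ with $\alpha_0\in C^\times$ arbitrary; then $(*_\alpha)$ holds at all but countably many points above each point of $\Sigma$. Suppose that $(\psi-\alpha)\Lambda=d$ over $A'$. Given $y\in\Delta_{A'}$ and $\mu\in A'M$ with $(\psi-\alpha)y=\mu_0$, put
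\[
z=dy+s\Lambda^*\big(\mu_\infty-\omega(\pi)^{-1}w\Res_{\O^\times}y\big).
\]
We have $\Lambda^*(\psi-\alpha)^*=d$. By \eqref{eq:theta}, at each point above $\Sigma$ where $(*_\alpha)$ holds, $z$ is $d$ times the element provided by $(*_\alpha)$. By density, $\Theta_\alpha z=d\mu$. In the first situation $z\in M$. In the second $z|_{X=0}\in M$, since $M_x=M_x^\perp$ and a non-zero element of $C\langle X\rangle$ has finitely many zeros.

\emph{Step 2: finite generation.} Choose $\alpha$ as in Proposition \ref{psi}(2) and as in the first situation. Step 1 extends each $y_i$ to an eigenvector $\tilde y_i\in M$ of $a$. After increasing $\rho_0$, the elements $\mu_i=g_{1,1}^{-1}\tilde y_i\in M$ are as in \S\ref{ss:fin}. Let $z\in Z(N)$ be defined on $[\rho,1[$. Lemma \ref{reg}, applied to $z$ and $s^{-1}z$, shows that $z$ is defined on $[\rho',1[$ with $|z|_{\rho'}\le c|z|_\rho$, whenever $\rho^q<\rho'\leq\rho$ and $\rho'\geq\rho_0$. By iteration, $Z(N)$ is a closed submodule of $\E^{[\rho_0,1[}\otimes N$, and Lemma \ref{fin} applies to it. Now $\Xi(\E)$ lies in the $\D_A$-module generated by the $\mu_i$ and $s\mu_i$. So $Z(N)$ is finitely generated, hence coadmissible.

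\emph{Step 3: proof of (1) and (2).} Let $\overline M$ be the image of $M$ in $\E_x$. By Step 2 for $N=A/\m$, the inclusions $\Xi(\E_x)\subset\overline M\subset\overline M^\perp$ have finite codimension. Let $\alpha_0\in C^\times$. We claim that $\Theta_{\alpha_0}$ is surjective on $\overline M$ and injective on $\E_x/\overline M$.

Use the second situation, with $\Lambda$ and $d$ given by Proposition \ref{psi}(1) at the point $(x,0)$. For $y\in\Delta$ and $\mu\in M$, the element $y'=dy+\Lambda(\mu_0-(\psi-\alpha)y)$ satisfies $(\psi-\alpha)y'=d\mu_0$. Apply Step 1 to $(y',d\mu)$, specialize, and divide by $d(x,0)^2$. We obtain $\tilde z\in\overline M$ with $\Theta_{\alpha_0}\tilde z=\mu(x)$, which proves surjectivity. If $z\in\E_x$ and $\Theta_{\alpha_0}z=\mu(x)$, choose $y$ lifting $z_0$. Then $\tilde z_0=z_0$. By \eqref{eq:theta}, $(z-\tilde z)_\infty$ is killed by $(\psi-\alpha_0)^*$, which is injective. So $z\in\overline M$, and the claim follows.

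Injectivity for all $\alpha_0$ gives $\overline M^\perp=\overline M$ and $M(\Delta_x)\subset\overline M$. The space $M(\Delta_x)$ contains the $\mu_i(x)$, hence $\Xi(\E_x)$, so it has finite codimension in $\overline M$. Surjectivity for all $\alpha_0$ then gives $M(\Delta_x)=\overline M$.

The proof of Lemma \ref{fin} shows that $\Xi$ has finite-dimensional kernel and cokernel on $\overline M$. Since $\Xi\colon\E_x\to\overline M$ is continuous, $\overline M$ is a topological direct summand of $\E_x$. The pairing thus identifies $\Pi(\Delta_x)$ with $\overline M^*\otimes\omega$, which proves (2).

\emph{Step 4: proof of (3).} By (1), $Z(N')=\overline M\otimes N'$ whenever $\m N'=0$. Hence $Z(N)\to\overline M\otimes N/\m N$ is onto, with kernel $Z(\m N)$, and $Z(\m^nN)\subset\m^nZ(N)+Z(\m^{n+1}N)$ for all $n$. It remains to prove that $Z(\m^nN)\subset\m Z(N)$ for large $n$.

Let $a_1,\dots,a_r$ be power-bounded generators of $\m$. Let $B=A\langle X_1,\dots,X_r\rangle$ act on $N\langle X\rangle$ by $X_i\mapsto a_iX$, and let $N'$ be the $B$-submodule generated by $N$. Let $Y\subset\E_B\otimes_BN'$ be the $B$-module spanned by all the $Z(\m^nN)X^n$. It is stable under $\Xi$ and orthogonal to $M$, so Lemmas \ref{reg} and \ref{fin} apply over $B$. Thus $Y\subset\Xi(\E_B\otimes_BN')+\sum_{n\le n_0}B\cdot Z(\m^nN)X^n$ for some $n_0\geq0$. For $n>n_0$, the coefficient of $X^n$ gives $Z(\m^nN)\subset\Xi(\E\otimes\m N)+\m Z(N)=\m Z(N)$.
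\end{proof}

\subsection{Subrepresentations}

Let $\FF$ be the field of germs of meromorphic functions near the boundary of the disc. If $\Delta$ is irreducible, then $\Delta_\FF=\FF\otimes\Delta$ is simple as a $(\varphi,\Gamma)$-module over $\FF$. Its endomorphisms are scalars, because their characteristic polynomials have coefficients in $\FF^\Gamma=C$. For a $G$-stable subspace $Y$ of $\E$, let $Y_\FF$ be the $\FF$-span of the $z_0$, $z\in Y$. By \eqref{eq:sheaf}, $Y_\FF\subset\FF\varphi(Y_\FF)$. Comparing dimensions, $Y_\FF$ is a sub-$(\varphi,\Gamma)$-module.

\begin{prop}\label{sub}
Let $\Delta_1,\dots,\Delta_h$ be irreducible fibres of families as in \S\ref{ss:fam}. Let $Y\subset\bigoplus M(\Delta_i)$ be closed and $G$-stable, with $Y_\FF=\bigoplus(\Delta_i)_\FF$. Then $(\bigoplus M(\Delta_i))/Y$ is killed by an ideal of finite codimension of $U(\slt)$.
\end{prop}

\begin{proof}
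Write $\Delta,\E,M$ for the direct sums; the results of \S\ref{ss:fin} hold for them with the same proofs. Let $Y^\perp_\rho=Y^\perp\cap\E^{[\rho,1[}$ for $\rho>\rho_0$, and choose $\rho'\ge\rho_0$ with $\rho^q<\rho'<\rho$. The quotient of $\Delta^{[\rho',\rho]}$ by the submodule generated by the $z_0$, $z\in Y$, has finite and $\Gamma$-stable support. This support consists of zeros of $t$, so some $t^n$ kills the quotient.

Let $z\in Y_\rho^\perp$. By Lemma \ref{reg}, $t^nz_0$ and $t^nz_\infty$ extend to $[\rho',1[$, with norms at $\rho'$ at most $c|z|_\rho$. As $t$ has finitely many zeros on $[\rho',\rho]$, the space $Y^\perp_{\rho'}$ has finite codimension in $Y_\rho^\perp$. It also satisfies the hypotheses of Lemma \ref{fin}. Hence $Y_\rho^\perp/M$ is finite-dimensional.

The dual $Y^\perp/M$ of $M/Y$ is thus a union of finite-dimensional representations of $\slt$. They are semisimple, and only finitely many irreducible ones occur, since the Casimir element is a scalar on each $\Delta_i$.
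\end{proof}

\subsection{The multiplicity module}

The next functor is a relative of those studied by Breuil and Ding \cite{BD}.

\begin{prop}\label{mult}
In the setting of \S\ref{ss:fam}, let $\M$ be a finitely generated coadmissible $\D_A$-module with a compatible $A$-linear action of $G$. The functor $N\mapsto\Hom_{\D_A,G}(\M,Z(N))$ on finite $A$-modules is represented by a finite $A$-module $\HH$.
\end{prop}

\begin{proof}
Let $\mathbf m$ be a column of $h$ generators of $\M$. For $g\in G$ write $g\mathbf m=L_g\mathbf m$, with $L_g$ a matrix over $\D_A$. A map $f$ is determined by $y=f(\mathbf m)_0\in\Delta^h\otimes N$, because $f(\mathbf m)=y+sL_{s^{-1}}y$. By \eqref{eq:sheaf}, $y=\sum_b\eta(b)\varphi(L_{g_{b,1}^{-1}}y)$ and $y=\psi(L_ay)$. So $y$ is fixed by the smoothing operator
\[
\pr_0^+\circ\sum\nolimits_b\eta(b)\varphi L_{g_{b,1}^{-1}}+\pr_0^-\circ\psi L_a.
\]
By Lemma \ref{smooth}, $y=\sum_{l=1}^ry_l\otimes\lambda_l(y)$, with $y_l\in\Delta^h$ and forms $\lambda_l$ independent of $N$ and $f$.

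A tuple $(n_l)\in N^r$ comes from a map $f$ exactly when $y=\sum y_l\otimes n_l$ satisfies $\lambda_l(y)=n_l$, and $\mathbf m\mapsto y+sL_{s^{-1}}y$ respects the relations of $\M$, commutes with $G$ and has values orthogonal to $M$. On coefficients, these conditions are equations $\sum a_ln_l=0$, with $a_l\in A$ independent of $N$. Let $\HH$ be the quotient of $A^r$ by the corresponding vectors $(a_l)$.
\end{proof}

\section{Local-global compatibility}\label{s:glob}

Put $\M=S^*\otimes\omega$. The restriction of $\widehat S\otimes W^\vee$ to $I$ is a direct summand of finitely many copies of the space of continuous functions on $I$ with central character $\omega$. So $\M$ is a finite projective $\D$-module.

\subsection{Classical points}\label{ss:classical}

The ring $\T$ is a quotient of some $\O_L[[X_1,\dots,X_r]]$ and carries a Galois representation of rank $2$ \cite{Tay}. We let uniformizers correspond to geometric Frobenii, give the cyclotomic character weight $1$, and normalize this representation to have determinant $\zeta\chi_{\rm cyc}$. Suppose that $x$ is classical, with local factor $\pi_{\mathfrak p}\otimes\bigotimes_\tau(\Sym^{k_\tau-1}\otimes\det^{j_\tau})^\tau$. Then $V_x$ is de Rham with weights $j_\tau,j_\tau+k_\tau$, and its Frobenius-semisimplified Weil--Deligne representation is the Langlands parameter of $\pi_{\mathfrak p}\otimes|\det|^{1/2}$ \cite{Ski}.

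Enlarging $L$, choose distinct smooth characters $\varepsilon_1^0,\varepsilon_2^0$ of $\O^\times$ with product $\omega\sigma^{-\kappa}$. Let $\pi^e$ be the conductor of their ratio, and let $\varepsilon$ be the character $g\mapsto(\varepsilon^0_1/\varepsilon^0_2)(g_{11})\varepsilon_2^0(\det g)$ of $I_e$. For integers $k\ge1$ and $j$ with $2j+k-1=\kappa$, consider the irreducible representation
\[
E_k=(\mathrm{Ind}_{I_e}^I\varepsilon)\otimes\Sym^{k-1}\otimes{\det}^j.
\]
Locally algebraic vectors are classical forms, and $\varepsilon$ is a type for principal series \cite{Hen}. Hence
\begin{equation}\label{eq:class}
\Hom_I(E_k,S)=\bigoplus\nolimits_x\Hom_G(\pi_x,S[x]).
\end{equation}
The sum is over finitely many classical points. To each belong smooth characters $\varepsilon_i$ of $F^\times$ extending $\varepsilon_i^0$, and $\pi_x$ is the subrepresentation of locally polynomial functions of degree less than $k$ in either of
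\[
B_x=B(\sigma^{j+k}\varepsilon_1,\sigma^j\varepsilon_2),\qquad B'_x=B(\sigma^{j+k}\varepsilon_2,\sigma^j\varepsilon_1).
\]
Call $x$ \emph{good} if every $G$-map $\pi_x\to S[x]$ extends to $B_x$ and to $B'_x$. The set $\Sigma$ of good points, for all $k$, is countable and stable under $\mathrm{Gal}(\qbar/L)$.

\begin{lemm}\label{bad}
The total dimension of the terms of \eqref{eq:class} with $x$ not good is bounded independently of $k$.
\end{lemm}

\begin{proof}
The matrix $g_{b,1}$ acts on $B_x$ by $\phi(y)\mapsto\lambda\phi((y-b)/\pi)$, where $\lambda=(\sigma^{j+k}\varepsilon_1\chi^{-1})(\pi)$. Define $\lambda'$ likewise for $B_x'$. Then $v(\lambda)+v(\lambda')-k$ is a constant.

We first run the argument of Amice--V\'elu and Vishik, cf.\ \cite{Bre}. Let $\iota\colon\pi_x\to S[x]$. On the Banach space $\widehat S\otimes W^\vee$, the $g_{b,n}$ have norm $O(c_0^n)$, with $c_0$ depending only on $W$. If $\phi\in\pi_x$ is polynomial on all the discs $g_{b,n}\O$ and $sg_{b,n}\O$, it follows that $\|\iota(\phi)\|\le c(c_0/|\lambda|)^n\|\phi\|_\infty$. Any $\phi\in B_x$ has Taylor approximations $\phi_n$ of this kind with $\|\phi-\phi_n\|_\infty=O(|\pi|^{nk})$. If $c_0|\pi|^k<|\lambda|$, the limit of the $\iota(\phi_n)$ exists and does not depend on the approximations. It defines a continuous $G$-equivariant extension of $\iota$. So there is a constant $c_1$ such that $x$ is good when $v(\lambda)>c_1$ and $v(\lambda')>c_1$.

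By symmetry it remains to bound the terms with $v(\lambda)\le c_1$, which we do as in \cite{Buz}. Evaluating automorphic forms at representatives of the finitely many double cosets of level $I_e$ gives linear forms $\mathrm{ev}_1,\dots,\mathrm{ev}_h$ on $S$. Their $I_e$-translates separate points, and each $\mathrm{ev}_i\circ g_{b,1}$ is a linear combination of such translates. Let $\xi=\iota(\mathbf 1_\O)$. The polynomials $f_i(y)=\mathrm{ev}_i(\mat10{\pi^ey}1\xi)$ have degree less than $k$ and determine the element of \eqref{eq:class}. We have $\lambda\xi=\sum_{b\in\O/\pi}g_{b,1}\xi$, and
\[
\mat10{\pi^ey}1g_{b,1}=g_{b,1}\Big(1+\pi^ey\mat{-b}{-b^2/\pi}\pi b\Big).
\]
So $\lambda f_i(y)$ is a combination, with coefficients bounded independently of $k$, of terms $l(y)^{k-1}f_{i'}(l'(y)/l(y))$, where $l,l'\in\O+\O\pi y$. This formula does not depend on $x$ and defines an operator on $h$-tuples of polynomials of degree less than $k$. In the monomial basis, its rows indexed by $y^n$ are divisible by $\pi^{n-c_2}$, with $c_2$ independent of $k$. The $N$-th coefficient of its characteristic series thus has valuation at least $N^2/2h-O(N)$. This bounds the number of eigenvalues of valuation at most $c_1$.
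\end{proof}

\begin{lemm}\label{good}
For $x\in\Sigma$, there is a principal structure $M_x$ on $\Delta(V_x)$, with a continuous $G$-map $M_x\to\pi_x^*\otimes\omega$, such that the transpose of every $G$-map $\pi_x\to S[x]$ lifts to a continuous $G$-map $S[x]^*\otimes\omega\to M_x$.
\end{lemm}

\begin{proof}
By \eqref{eq:ps}, restriction to $\O$ in $B_x$ and in $B_x'$ gives maps from $\pi_x^*\otimes\omega$ to $\R(\sigma^j\varepsilon_2)/t^k$ and to $\R(\sigma^j\varepsilon_1)/t^k$. A zero of $t$ is a smooth character $\xi$ of $\O$, and at this zero both maps record the values on the functions $y^i\xi(y)\mathbf 1_\O(y)$, $i<k$. In the Kirillov model of the smooth part of $\pi_x$, the two vectors $\xi\mathbf 1_\O$ are $\varepsilon_1$ and $\varepsilon_2$ times the Fourier transform of $\xi\mathbf 1_\O$. If $\xi$ has large conductor, both $\varepsilon_i$ are constant on the support of this transform. The two maps then differ at $\xi$ by a non-zero scalar. These scalars identify the two torsion $(\varphi,\Gamma)$-modules.

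For $(c:c')\in\P^1(C)$, put
\begin{align*}
\Delta_{c,c'}&=\{(z,z')\in\R(\sigma^j\varepsilon_2)\oplus\R(\sigma^j\varepsilon_1):cz\equiv c'z'\bmod t^k\},\\
M_{c,c'}&=\{(\mu,\mu')\in(B_x\oplus B_x')^*\otimes\omega:c\mu|_{\pi_x}=c'\mu'|_{\pi_x}\}.
\end{align*}
Then $M_{c,c'}\subset\Delta_{c,c'}\boxtimes_\omega\P^1$. If, say, $c'\ne0$, the first projection is onto, with kernel $\R^+(\sigma^{j+k}\varepsilon_1)\boxtimes_\omega\P^1$. So $M_{c,c'}$ is a principal structure.

The Weil--Deligne representation of $V_x$ is $\varepsilon_1\oplus\varepsilon_2$. Hence $\Delta(V_x)$ is a lattice with weights $j,j+k$ in $(\R(\varepsilon_1)\oplus\R(\varepsilon_2))[1/t]$. Such a lattice is determined by its completion at one zero of $t$ near the boundary. This completion is $\nabla$-stable, so it is given by a line in $C^2$. The $\Delta_{c,c'}$ give all lines, so $\Delta(V_x)=\Delta_{c,c'}$ for some $(c:c')$. Take $M_x=M_{c,c'}$. If $\mu$ and $\mu'$ are the transposes of the two extensions of a map $\pi_x\to S[x]$, then $(c'\mu,c\mu')$ has values in $M_x$. Restricting a component with non-zero coefficient to $\pi_x$, and dividing by that coefficient, recovers the transpose of the given map.
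\end{proof}

\subsection{Density}

For large $n$, all the $\check E_k=E_k^*\otimes\omega$ are $\D_n$-modules, and \eqref{eq:class} equals $\Hom_{\D_n}(\M_n,\check E_k)$. Call a map \emph{good} if it lies in the sum of the terms indexed by good points. The next lemma is a variant of the capture argument of \cite{CDP}.

\begin{lemm}\label{dense}
For every $n$ there is $n'\ge n$ such that any element of $\M_{n'}$ killed by all good maps has zero image in $\M_n$.
\end{lemm}

\begin{proof}
The $\mu\in\D_{n'}$ whose rank on $\check E_k$ is bounded in $k$ form a two-sided ideal $\mathfrak j$. Embed $\M$ as a summand of $\D^h$. By Lemma \ref{bad}, the coordinates of an element killed by all good maps lie in $\mathfrak j$. So it suffices to show that $\mathfrak j$ maps to zero in $\D_n$.

Since $\mathfrak j$ is finitely generated as a left ideal, the vectors of $\check E_k$ killed by $\mathfrak j$ have bounded codimension. They form a submodule, so $\mathfrak j$ kills $\check E_k$ for large $k$. Non-zero polynomials in the Casimir element are not zero divisors in $\D_n$. After multiplying by one of them, we are reduced to an element $\mu$ which kills every $\check E_k$.

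Such a $\mu$ kills the products of a coefficient of the smooth factor of $\check E_k$ with an algebraic function on $\GL_2$ of degree $\kappa$. On each coset of $I_e$, some such product vanishes nowhere, and vanishes off that coset. Dividing by it, we get a distribution on a compact subset of $\mathrm{PGL}_2(F)$ which kills algebraic functions. As $\mathrm{PGL}_2$ is affine, this subset has a basis of neighbourhoods $\mathcal U$ which are Weierstrass domains, and algebraic functions are dense in each $\O(\mathcal U)$. The duals of the $\O(\mathcal U)$ and the $\D_n$ define the same topology on distributions. Hence $\mu$ maps to zero in $\D_n$ if $n'$ is large enough.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\M_x=S[x]^*\otimes\omega$. Take any large $n$, so that $(\M_x)_n\ne0$, and let $n'$ be as in Lemma \ref{dense}.

\emph{Step 1: the family.} The $X_i$ are topologically nilpotent on the dual of an $I$-stable lattice of $\widehat S\otimes W^\vee$, which is finite over an Iwasawa algebra. So they have spectral radius less than $1$ on $\M_{n'}$. Their action extends to the affinoid algebra $\mathcal A$ of a closed polydisc of radius less than $1$, and this polydisc contains $\Sigma$. Let $\mathfrak a\subset\mathcal A$ be the ideal of $\Sigma$, and $A=\mathcal A/\mathfrak a$. Then $A$ is reduced, it is defined over $L$, and $\T$ maps to it. Good maps kill $\mathfrak a\M_{n'}$, so $\mathfrak a\M_n=0$. In particular $x\in\Sp A$; let $\m$ be its ideal.

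By Proposition \ref{app}, $V_x$ is de Rham away from $\sigma$, and the modules $\Delta(V_{x'})$ form a family over $A$ with determinant $\omega\chi$. Its fibre $\Delta$ at $x$ is irreducible by Lemma \ref{irr}. By Lemma \ref{good}, Theorem \ref{family} applies. This proves everything except the description of $S[x]$.

\emph{Step 2: an embedding.} Let $\M_A=A\hot_\T\M$, so that $(\M_A)_{n'}=\M_{n'}/\mathfrak a\M_{n'}$ and $(\M_A)_n=\M_n$. Proposition \ref{mult} gives a universal map $\M_A\to Z(\HH)$; let $Q$ be its cokernel. For $x'\in\Sigma$ we have $M_{x'}\subset Z(A/\m_{x'})$. So by Lemma \ref{good} and \S\ref{ss:coad}, good maps kill the kernel at level $n'$. Its image generates the kernel at level $n$, which is therefore zero by Lemma \ref{dense}. We obtain an exact sequence
\begin{equation}\label{eq:main}
0\to\M_n\to Z(\HH)_n\to Q_n\to0.
\end{equation}
By Theorem \ref{family}(3), the universal map reduces modulo $\m$ to the evaluation map
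\[
\mathrm{ev}\colon\M_x\to M(\Delta)\otimes H,\qquad H=\Hom_{\D,G}(\M_x,M(\Delta))^*=\HH/\m\HH.
\]
This map does not depend on $n$. Its image $Y$ lies in $M(\Delta)\otimes H'$ for no proper subspace $H'\subset H$, so $Y_\FF=\Delta_\FF\otimes H$. By Proposition \ref{sub}, its cokernel $Q_x$ is killed by an ideal $\mathfrak i\subset U(\slt)$ of finite codimension.

\emph{Step 3: $Q_x=0$.} The terms of \eqref{eq:main} are finite over the noetherian ring $A\hot\D_n$, and $\m$ is central. By the Artin--Rees lemma, the sequence stays exact after $\m$-adic completion, and these completions agree with the derived ones. Weyl's theorem gives $\mathfrak i^2=\mathfrak i$. So $\mathfrak i$ kills the completion $\widehat Q_n$, which is thus a sum of finite-dimensional representations $W_0$ of $\slt$.

The module $\M_n$ is finite projective over a completed enveloping algebra of $\slt$. By the Koszul resolution, $H^i(\slt,W_0^*\otimes\M_n)$ vanishes for $i\ne3$ and is finite-dimensional for $i=3$. Derived completion commutes with the finite complex computing this cohomology, and keeps a finite-dimensional module in its degree. Hence $H^1(\slt,W_0^*\otimes\widehat\M_n)=0$.

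Every element of $\widehat Q_n$ therefore lifts to an element of the completion of $Z(\HH)_n$ killed by $\mathfrak i$. Let $T_n\subset(M(\Delta)\otimes H)_n$ be the submodule killed by $\mathfrak i$. Reducing modulo $\m$, we find that $T_n\to(Q_x)_n$ is onto, for every large $n$. Each $T_n$ is finitely generated and killed by $\mathfrak i$, hence finite-dimensional. Moreover $\varprojlim T_n=0$, because $\mathfrak i$ contains a power of $u^+$ and $t$ is injective on $\Delta$. So $T_{n''}\to T_n$ is zero for large $n''$. As the transition maps of the $(Q_x)_n$ are onto, $Q_x=0$.

\emph{Step 4.} Now $\widehat Q_n=0$. Completing \eqref{eq:main} and reducing modulo $\m$ shows that $\mathrm{ev}$ is an isomorphism at every large level $n$. So $\M_x\cong M(\Delta)\otimes H$, and dually $S[x]\cong\Pi(\Delta)\otimes H^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let $\Delta$ and $\Delta'$ both be as in Theorem \ref{main}, and let $Y$ be the graph of a non-zero continuous $G$-map $M(\Delta)\to M(\Delta')$. The quotient by $Y$ is $M(\Delta')$, which no power of $u^+$ kills. By Proposition \ref{sub}, $Y_\FF$ is a proper submodule, hence the graph of an isomorphism $\Delta_\FF\cong\Delta'_\FF$. The $z_0$, for $z\in M(\Delta)$, generate $\Delta$, so this isomorphism maps $\Delta$ into $\Delta'$. An isomorphism of eigenspaces gives non-zero maps in both directions. The composite of the two resulting isomorphisms is a scalar, so $\Delta\cong\Delta'$.

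(2) Apply Proposition \ref{sub} to the orthogonal of the subrepresentation. The Casimir element acts as on a finite-dimensional representation only if the roots of $P$ differ by a non-zero integer.

(3) Let $j<j+k$ be the weights. As $V_x$ is de Rham at $\sigma$, there is a sub-$(\varphi,\Gamma)$-module $t^k\Delta\subset\Delta'\subsetneq\Delta$ with $\nabla=j+k$ on $\Delta'/t\Delta'$. It is a $P$-module. The image of $M(\Delta)$ in $(\Delta\boxtimes_\omega\P^1)/(\Delta'\boxtimes_\omega\P^1)$ is non-zero. It is killed by the ideal generated by $(u^+)^k$, which has finite codimension in $U(\slt)$. So $S[x]$ has non-zero $\slt$-finite vectors, and they are locally algebraic because $j$ is an integer.
\end{proof}

\appendix
\section{Lubin--Tate $(\varphi,\Gamma)$-modules of families of Galois representations}

\begin{prop}\label{app}
Let $A_0$ be a reduced $L$-affinoid algebra, $A=A_0\hot_LC$, and $V$ a continuous representation $\mathcal G_F\to\GL_2(A_0^\circ)$. Suppose that, at a Zariski dense set of points, $V$ is de Rham with weights $j_\tau<j_\tau+k_\tau$ at each $\tau\ne\sigma$. Then this holds at every point, and there is an analytic $(\varphi,\Gamma)$-module over $\R_A$ whose fibre at each $\qbar$-point $x$ is $\Delta(V_x)$. Its determinant is constant if that of $V$ is.
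\end{prop}

\begin{proof}
Let $D$ be the cyclotomic $(\varphi,\Gamma)$-module of $V$ \cite{BC}, and factor the cyclotomic period as $\prod_\tau\mathfrak t_\tau$, up to a unit, as in \cite[\S6.2]{KPX}. Fix $\tau\neq\sigma$. By density the Sen weights on $D/\mathfrak t_\tau$ are constant. The inverse image in $D$ of the summand of weight $j_\tau+k_\tau$ is a $(\varphi,\Gamma)$-module. Its formation commutes with base change, and the smaller weight has increased by $1$. After $k_\tau$ steps the two weights are equal. The Sen operator is then scalar exactly at the points which are de Rham at $\tau$, hence everywhere. Multiply by $\mathfrak t_\tau^{-j_\tau-k_\tau}$, and do this for all $\tau\ne\sigma$. We get a family $D'$ with $\nabla D'\subset\mathfrak t_\tau D'$, whose fibres are the modified $B$-pairs.

We now run Berger's descent \cite[\S6]{Ber} with coefficients in $A$. Let $J=[\rho,\rho^{1/q^2}]$, with $\rho$ the radius of a torsion point of large order. Let $\widetilde{\mathbf B}^J_F$ be the ring attached in \cite[\S3]{Ber} to the Lubin--Tate tower, and $\mathbf B=A\hot_F\widetilde{\mathbf B}_F^J$. We use three facts from \cite[Theorem 4.4 and \S5]{Ber}. They extend from $L$ to $A$ by choosing a Schauder basis of $A$. Here $\Gamma_m=1+\pi^m\O$, analyticity is over $\qp$, and $\tau$ runs through the embeddings other than $\sigma$.
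\begin{itemize}
\item There are locally analytic $y_\tau,t_\tau\in\mathbf B$ and units $v_\tau$ such that the $\partial_\tau=(t_\tau v_\tau)^{-1}\nabla_\tau$ are commuting derivations of the locally analytic vectors, with $\partial_\tau y_{\tau'}=\delta_{\tau\tau'}$.
\item The $y_\tau$ lie in the closure of $\bigcup_n\varphi^{-n}(\R_A^{J_n})$.
\item For each $m$, the $\Gamma_m$-analytic vectors killed by all $\partial_\tau$ lie in a single $\varphi^{-n}(\R_A^{J_n})$.
\end{itemize}
The element $t_\tau$ is an eigenvector of $\Gamma$, and multiplication by it is injective with closed image. So $\partial_\tau$ is a bounded operator on the $\Gamma_m$-analytic vectors, for large $m$.

Let $\breve F$ be the completed maximal unramified extension. The ring attached to the maximal abelian extension of $F$ is $\breve F\hot_F\widetilde{\mathbf B}_F^J$, and it contains the cyclotomic Robba ring. Using $\breve F\to C$, we can thus form the $\mathbf B$-module $\widetilde D=\mathbf B\otimes D'$. The group $\Gamma$ acts on it as the inertia group. Frobenius acts after composition with the Galois element attached to $\pi$. The module $\widetilde D$ has locally analytic generators $e_i\in D'$, and $\nabla_\tau e_i\in t_\tau\widetilde D$ by the choice of $D'$. So the $\partial_\tau$ are bounded on the $\Gamma_m$-analytic vectors of $\widetilde D$ and of its dual.

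Choose $y'_\tau\in\bigcup_n\varphi^{-n}(\R_A^{J_n})$ very close to $y_\tau$. Then choose $m'\ge m$ such that the $\Gamma_{m'}$-analytic norm of $y'_\tau-y_\tau$ equals its norm. For $z$ a $\Gamma_m$-analytic vector, the series
\[
\mathsf E(z)=\sum\nolimits_{\mathbf n}(y'-y)^{\mathbf n}\,\partial^{\mathbf n}z/\mathbf n!
\]
converges to a $\Gamma_{m'}$-analytic vector killed by the $\partial_\tau$. The operation $\mathsf E$ respects tensor products and pairings. Write $\mathrm{id}=\sum e_i\otimes e_i^\vee$ with $e_i^\vee\in D'^\vee$. Then $\mathrm{id}=\sum\mathsf E(e_i)\otimes\mathsf E(e_i^\vee)$.

By the third fact, the idempotent matrix $\langle\mathsf Ee_i,\mathsf Ee_l^\vee\rangle$ has entries in some $\varphi^{-n}(\R_A^{J_n})$. After increasing $n$, so do the matrices of $\Gamma$, and likewise those of $\varphi^{\pm1}$ on the overlaps. The $\varphi^n\mathsf E(e_i)$ therefore span a projective $\R_A^{J_n}$-module with a $\sigma$-analytic action of $\Gamma$, which Frobenius spreads out to the boundary. A vector bundle on a half-open annulus over $\Sp A$ is finitely generated \cite[\S2.6]{KL}, so we obtain a $(\varphi,\Gamma)$-module.

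An isomorphism between two such descents has its matrix in some $\varphi^{-n}(\R_A)$, hence in $\R_A$ because it commutes with $\varphi$. This uniqueness identifies the fibres and the determinant.
\end{proof}

\begin{lemm}\label{irr}
If $V$ is not trianguline over $\qbar$, then $\Delta(V)$ is irreducible.
\end{lemm}

\begin{proof}
The module $\Delta=\Delta(V)$ is defined over a finite extension $L$. A stable line in $\Delta_\FF$ defined over a finite extension of $L$ would give a sub-$B$-pair of rank $1$, and so a triangulation of $V$. If $\Delta_\FF$ has exactly one stable line, that line is invariant under $\mathrm{Gal}(\qbar/L)$, hence defined over $L$ by the Ax--Sen--Tate theorem. If it has several, it has a non-scalar endomorphism. By equivariance, this endomorphism lies in $(t^{-n}\mathrm{End}\,\Delta)^{\varphi=1,\Gamma=1}$ for some $n$. That space commutes with $\hot_LC$, so a non-scalar endomorphism exists over $L$. An eigenspace of it is a stable line defined over a finite extension.
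\end{proof}

\begin{thebibliography}{99}
\bibitem{Ard} K. Ardakov, Equivariant $\mathcal D$-modules on rigid analytic spaces, \emph{Ast\'erisque} 423 (2021).
\bibitem{Ber} L. Berger, Multivariable $(\varphi,\Gamma)$-modules and locally analytic vectors, \emph{Duke Math. J.} 165 (2016).
\bibitem{BC} L. Berger and P. Colmez, Familles de repr\'esentations de de Rham et monodromie $p$-adique, \emph{Ast\'erisque} 319 (2008).
\bibitem{Bre} C. Breuil, Remarks on some locally $\qp$-analytic representations of $\GL_2(F)$ in the crystalline case, \emph{London Math. Soc. Lecture Note Ser.} 393 (2012).
\bibitem{BD} C. Breuil and Y. Ding, Sur un probl\`eme de compatibilit\'e local-global localement analytique, \emph{Mem. Amer. Math. Soc.} 290 (2023).
\bibitem{Buz} K. Buzzard, Families of modular forms, \emph{J. Th\'eor. Nombres Bordeaux} 13 (2001).
\bibitem{Col10} P. Colmez, Repr\'esentations de $\GL_2(\qp)$ et $(\varphi,\Gamma)$-modules, \emph{Ast\'erisque} 330 (2010).
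\bibitem{Col16} P. Colmez, Repr\'esentations localement analytiques de $\GL_2(\qp)$ et $(\varphi,\Gamma)$-modules, \emph{Represent. Theory} 20 (2016).
\bibitem{CD} P. Colmez and G. Dospinescu, Compl\'et\'es universels de repr\'esentations de $\GL_2(\qp)$, \emph{Algebra Number Theory} 8 (2014).
\bibitem{CDP} P. Colmez, G. Dospinescu and V. Pa\v{s}k\={u}nas, The $p$-adic local Langlands correspondence for $\GL_2(\qp)$, \emph{Camb. J. Math.} 2 (2014).
\bibitem{Din} Y. Ding, Formes modulaires $p$-adiques sur les courbes de Shimura unitaires et compatibilit\'e local-global, \emph{M\'em. Soc. Math. Fr.} 155 (2017).
\bibitem{Dos} G. Dospinescu, Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique, \emph{Math. Ann.} 354 (2012).
\bibitem{Em} M. Emerton, Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\mathbf Q}$, preprint (2011).
\bibitem{GRJ} I. Gaisin and J. Rodrigues Jacinto, Arithmetic families of $(\varphi,\Gamma)$-modules and locally analytic representations of $\GL_2(\qp)$, arXiv:1703.01627.
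\bibitem{Hen} G. Henniart, Sur l'unicit\'e des types pour $\GL_2$, appendix to a paper of C. Breuil and A. M\'ezard, \emph{Duke Math. J.} 115 (2002).
\bibitem{KL} K. Kedlaya and R. Liu, Relative $p$-adic Hodge theory, II: imperfect period rings, arXiv:1602.06899.
\bibitem{KPX} K. Kedlaya, J. Pottharst and L. Xiao, Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{Kie} R. Kiehl, Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie, \emph{Invent. Math.} 2 (1967).
\bibitem{Poy} L. Poyeton, $F$-analytic $B$-pairs, arXiv:2011.04900.
\bibitem{QS} T. Qiu and B. Su, Locally analytic vectors in the completed cohomology of unitary Shimura curves, arXiv:2505.10290.
\bibitem{ST01} P. Schneider and J. Teitelbaum, $p$-adic Fourier theory, \emph{Doc. Math.} 6 (2001).
\bibitem{ST03} P. Schneider and J. Teitelbaum, Algebras of $p$-adic distributions and admissible representations, \emph{Invent. Math.} 153 (2003).
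\bibitem{Ski} C. Skinner, A note on the $p$-adic Galois representations attached to Hilbert modular forms, \emph{Doc. Math.} 14 (2009).
\bibitem{Tay} R. Taylor, On Galois representations associated to Hilbert modular forms, \emph{Invent. Math.} 98 (1989).
\bibitem{Zav} B. Zavyalov, Almost coherent modules and almost coherent sheaves, \emph{Mem. Eur. Math. Soc.} 19 (2025).
\end{thebibliography}

\end{document}
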